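\documentclass[11pt]{amsart}
\usepackage[margin=3.3cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{cl}{Claim}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Balanced maps and the Morse index]{Balanced maps, higher eigenvalues and the Morse index of minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the genus of a closed orientable two-sided minimal surface in a three-manifold of positive Ricci curvature is at most three times its Morse index. This settles the conjecture of Schoen, Marques and Neves in dimension three, with a constant independent of the ambient metric. A universal linear bound still holds when the scalar curvature is non-negative. The explicit constant comes from an extension of the Yang--Yau inequality to all eigenvalues: $\lambda_k\Area\le 8\pi\lfloor(\gamma+3k)/2\rfloor$ in genus $\gamma$. The proofs use sphere-valued maps orthogonal to $k$ prescribed functions, which we obtain by convex separation and from the topology of spaces of meromorphic functions.
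\end{abstract}

\maketitle

How large can the integral of a potential $V$ on a closed surface be if the operator $\Delta-V$ has only $k$ negative eigenvalues? For constant potentials, this is the isoperimetric problem for the renormalized Laplace eigenvalue $\bar\lambda_k=\lambda_k\Area$. For the Jacobi operator of a minimal surface, it is a question about the relation between the Morse index, the area and the genus.

\medskip

On the spectral side, Hersch \cite{hersch} proved that $\bar\lambda_1\le8\pi$ on the sphere. Yang and Yau \cite{yy} combined his argument with a meromorphic function of low degree, and their method gives (see \cite{ei})
$$\bar\lambda_1\le 8\pi\left\lfloor\frac{\gamma+3}{2}\right\rfloor$$
on orientable surfaces of genus $\gamma$. Improvements in large genus are given in \cite{kv}. Two kinds of estimates are classical for higher eigenvalues. The first kind is multiplicative, of the form $C(\gamma+1)k$ \cite{korevaar}\cite{gny}. The sharp inequality on the sphere \cite{knpp1} makes it explicit: $\bar\lambda_k\le8\pi k\lfloor(\gamma+3)/2\rfloor$, see \cite{knpp2}. The second kind is Hassannezhad's additive bound $A\gamma+Bk$ \cite{hassannezhad}, whose constants come from covering arguments and are far from that of Yang and Yau.

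\medskip

On the geometric side, a conjecture of Schoen, Marques and Neves \cite{marques}\cite{neves} states that in a closed manifold of positive Ricci curvature, the index of a closed embedded orientable minimal hypersurface is bounded below by a constant times its first Betti number. The closest results that we know are the following.
\begin{itemize}
\item Test functions built from harmonic one-forms give linear bounds in special ambient spaces: flat three-tori \cite{ros}, round spheres \cite{savo}, and manifolds with a suitably pinched Euclidean embedding, such as the compact rank one symmetric spaces \cite{acs}. See also \cite{gmr}.
\item In a closed three-manifold of positive scalar curvature, a bound on the index of an embedded minimal surface implies bounds on its area and genus \cite{ckm}. The proof is by compactness and gives no rate.
\item For general metrics, Song \cite{song} proved a linear bound whose constant depends on the area of the hypersurface.
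\end{itemize}
To our knowledge, the conjecture was open for general metrics in dimension three.

\medskip

The two questions are linked by the Gauss equation. The potential of the Jacobi operator has integral at least $8\pi(\gamma-1)$ if the Ricci curvature is non-negative, and at least $4\pi(\gamma-1)$ if the scalar curvature is non-negative. A bound $\int V\le A\gamma+Bk$ therefore controls the genus by the index as soon as $A<8\pi$ in the first case, and $A<4\pi$ in the second. We prove two such bounds.
\begin{itemize}
\item The first one is explicit, with $A=4\pi$ and $B=12\pi$, and it reduces to the Yang--Yau inequality for $k=1$ (Theorem \ref{theo:yy}). It implies that the genus is at most three times the index when $\Ric>0$, and it has a free boundary counterpart.
\item The second one allows any $A>\pi$, with a constant $B$ depending on $A$, and it does not require orientability (Theorem \ref{theo:loc}). It handles non-negative scalar curvature.
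\end{itemize}
We do not treat one-sided surfaces, nor the conjecture in higher dimensions.

\medskip

The proof of Theorem \ref{theo:loc} uses an argument from the variational method of Petrides \cite{petrides}. There, a convex separation argument on squares of eigenfunctions converts almost maximal metrics into almost sphere-valued maps, with no bound on the number of components, and compactness is then recovered in a weak topology, up to bubbles. We apply the separation argument with $k$ orthogonality conditions held fixed. It shows that an upper bound on $\bar\lambda_k$ in a conformal class is \emph{equivalent} to the existence of sphere-valued maps of controlled energy that satisfy any $k$ given conditions. We call such maps balanced. The gain is that maps, unlike eigenvalue bounds, can be cut off and glued.

Section \ref{sec1} contains the statements and this equivalence. In Section \ref{sec2} we look for balanced maps among meromorphic functions, in the weak topology where bubbles are forgotten. The argument there is topological: it combines Abel's theorem, the Andreotti--Frankel theorem and a theorem of Borsuk--Ulam type. In Section \ref{sec3} we glue a balanced map given by convex separation into a hyperbolic partition of unity. Section \ref{sec4} gives the applications to minimal surfaces.

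\section{The variational approach}\label{sec1}

\subsection{Notations and main results}

All surfaces are connected unless stated otherwise. Let $(\Sigma,g)$ be a closed surface and $\Delta=-\operatorname{div}\nabla$, with eigenvalues $0=\lambda_0<\lambda_1\le\cdots$. We set
$$\bar\lambda_k(g)=\lambda_k(g)\Area(\Sigma,g),\qquad\Lambda_k(\Sigma,[g])=\sup_{\tilde g\in[g]}\bar\lambda_k(\tilde g),\qquad\chi^-(\Sigma)=\max(-\chi(\Sigma),0).$$
For $V\in L^\infty(\Sigma)$, of arbitrary sign, we let
$$Q_V(u)=\int_\Sigma\left(|\nabla u|^2-V|u|^2\right)dA .$$
The index $\ind(V)$ is the largest dimension of a space of real functions on which $Q_V$ is negative definite. It depends only on the conformal class and on the measure $VdA$. The constant potential $V=\lambda_k(g)$ has index at most $k$ and integral $\bar\lambda_k(g)$.

If $\Sigma$ is a two-sided minimal surface immersed in a Riemannian three-manifold $N$, with unit normal $\nu$ and second fundamental form $A$, its Morse index is $\ind(|A|^2+\Ric(\nu,\nu))$. We denote by $R$ the scalar curvature of $N$, which need not be compact or complete.

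\begin{theo}\label{theo:main}
Let $\Sigma$ be a closed two-sided minimal surface of Morse index $k$, immersed in a Riemannian three-manifold.
\begin{enumerate}[(i)]
\item If $\Sigma$ is orientable of genus $\gamma$, then
$$\gamma\le 3k\ \text{ when }\Ric>0,\qquad\gamma\le3k+2\ \text{ when }\Ric\ge0 .$$
\item If $\Sigma$ is orientable, then without any curvature assumption
$$\int_\Sigma\left(R+|A|^2\right)dA\le8\pi(3k+1).$$
In particular $\Area(\Sigma)\le8\pi(3k+1)/R_0$ when $R\ge R_0>0$.
\item If $R\ge0$, then $-\chi(\Sigma)\le Ck$ for a universal constant $C$, whether or not $\Sigma$ is orientable.
\end{enumerate}
\end{theo}

A closed three-manifold with $\Ric>0$ is a spherical space form \cite{hamilton}. It is therefore orientable, and its orientable surfaces are two-sided. Hence (i) proves the conjecture in dimension three, in the form $b_1(\Sigma)\le6k$. The linear rate is optimal, since the Lawson surfaces $\xi_{\gamma,1}\subset\Sp^3$ with $\gamma\geq 2$ have index $2\gamma+3$ \cite{kw}. In flat tori and in the round sphere, the constants of \cite{ros} and \cite{savo} are better than ours.

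Theorem \ref{theo:main} follows from the next two results.

\begin{theo}\label{theo:yy}
Let $\Sigma$ be a closed orientable surface of genus $\gamma$ and let $V\in L^\infty(\Sigma)$ satisfy $\ind(V)\le k$. Then
$$\int_\Sigma V\,dA\le8\pi\left\lfloor\frac{\gamma+3k}{2}\right\rfloor .$$
In particular $\bar\lambda_k(g)\le8\pi\lfloor(\gamma+3k)/2\rfloor$ for every metric $g$ on $\Sigma$.
\end{theo}

For $\gamma=k$ the bound equals $16\pi k$. Joining $k$ equilateral flat tori by thin necks shows that it cannot be replaced by anything smaller than $8\pi^2k/\sqrt3$, which is more than nine tenths of this value.

\begin{theo}\label{theo:loc}
For every $a>\frac14$ there is a constant $C_a$ such that, for every closed surface $\Sigma$ and every $V\in L^\infty(\Sigma)$,
$$\int_\Sigma V\,dA\le2\pi a\,\chi^-(\Sigma)+C_a\ind(V).$$
\end{theo}

\subsection{Balanced maps}

For a map $\Phi\in H^1(\Sigma,\ell^2)$ we write $E(\Phi)=\int_\Sigma|\nabla\Phi|^2dA$. Euclidean spaces are viewed as subspaces of $\ell^2$.

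\begin{defi}
Let $\beta=(\beta_1,\dots,\beta_k)\in L^2(\Sigma)^k$. A map $\Phi\in H^1(\Sigma,\ell^2)$ is $\beta$-balanced if $|\Phi|=1$ almost everywhere and $\int_\Sigma\Phi\,\beta_i\,dA=0$ for $1\le i\le k$.
\end{defi}

Suppose that $\ind(V)\le k$, and let $\varphi=(\varphi_1,\dots,\varphi_k)$ be the first $k$ eigenfunctions of $\Delta-V$. Then $Q_V\ge0$ on their orthogonal complement in $L^2$. Summing over the coordinates, we obtain as in \cite{hersch} that
\begin{equation}\label{eq:hersch}
\int_\Sigma V\,dA\le E(\Phi)\quad\text{for every $\varphi$-balanced map }\Phi .
\end{equation}
The following proposition is the converse of this remark.

\begin{prop}\label{prop:dual}
Let $(\Sigma,g)$ be a closed surface and $k\ge1$. For every $\beta\in L^2(\Sigma)^k$ there is a $\beta$-balanced map $\Phi$ with $E(\Phi)\le\Lambda_k(\Sigma,[g])$.
\end{prop}

For $k=1$, a statement of this kind is deduced in \cite[Proposition 2.2]{kps} from the min-max theory of \cite{ks}. We use instead the separation argument of \cite{petrides}, twice. Step 1 below is essentially due to Grigor'yan, Nadirashvili and Sire \cite{gns}, and the compactness up to rotations in Step 3 also appears in \cite{vinokurov}.

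\begin{proof}
We write $\Lambda=\Lambda_k(\Sigma,[g])$, which is finite by \cite{korevaar}.

\medskip
\noindent\textbf{Step 1: every $V_0\in L^\infty(\Sigma)$ with $\ind(V_0)\le k$ satisfies $\int V_0\le\Lambda$.}
\medskip

Fix $L>\|V_0\|_\infty$. The set of potentials with $|V|\le L$ and $\ind(V)\le k$ is weak-$\star$ compact, because negative definiteness on a given finite-dimensional space is an open condition. Let $V$ maximize $\int V$ in this set. We first prove that $V\ge0$.

Let $Z=\ker(\Delta-V)$, and call $W\in L^\infty$ admissible if $|V+W|\le L$. No admissible $W$ satisfies
\begin{equation}\label{eq:noW}
\int W>0\quad\text{and}\quad\int W\phi^2<0\ \text{ for all }\phi\in Z\setminus\{0\}.
\end{equation}
Indeed, let $\phi\in Z$ and let $w$ belong to the positive spectral subspace of $\Delta-V$. Under \eqref{eq:noW}, with $L^2$ norms,
$$Q_{V+tW}(\phi+w)\ge ct\|\phi\|^2+c\|w\|^2-Ct\left(\|\phi\|\|w\|+\|w\|^2\right)\ge0$$
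for small $t>0$. Then $\ind(V+tW)\le k$, which contradicts maximality.

Let $\mathcal K$ be the convex hull of the constant $-1$ and of the functions $\phi^2$, where $\phi\in Z$ and $\|\phi\|=1$. It is a compact convex subset of a finite-dimensional space. By the above, for each admissible $W$ some $\psi\in\mathcal K$ satisfies $\int W\psi\ge0$. The admissible set is convex, so the minimax theorem gives one $\psi\in\mathcal K$ which works for all admissible $W$. We write $\psi=|\Phi|^2-s$, where $s\ge0$, the finitely many coordinates of $\Phi$ lie in $Z$, and $(s,\Phi)\ne(0,0)$. Since $W$ is arbitrary,
$$V=-L\ \text{ a.e. on }\{\psi>0\},\qquad V=L\ \text{ a.e. on }\{\psi<0\}.$$
We have $\psi\in W^{2,p}$ for all $p<\infty$ and $\frac12\Delta\psi=V|\Phi|^2-|\nabla\Phi|^2$. Testing against $\psi_+$ gives
$$\frac12\int|\nabla\psi_+|^2\le-L\int\psi_+|\Phi|^2 .$$
Hence $\psi\le0$, and in particular $s>0$. Almost everywhere on $\{\psi=0\}$ we have $\Delta\psi=0$, that is, $sV=|\nabla\Phi|^2$. This proves that $V\ge0$.

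We may assume that $\int V>0$. The form $Q_V$ is non-negative on a closed subspace of $H^1$ of codimension at most $k$. This subspace does not contain $1$, so the Dirichlet energy is coercive on it. For $0<t<1$, the form $Q_{tV}=tQ_V+(1-t)E$ is then coercive on the same subspace. By the embedding $H^1\subset L^4$, so is $Q_\rho$ for every smooth positive $\rho$ close to $tV$ in $L^2$. This means that $\lambda_k(\rho g)\ge1$, hence $\int\rho\le\Lambda$. Letting $\rho\to tV$ and $t\to1$ gives $\int V_0\le\int V\le\Lambda$.

\medskip
\noindent\textbf{Step 2: construction of almost balanced maps.}
\medskip

Let $H\subset H^1(\Sigma)$ be the space of functions orthogonal to $\beta_1,\dots,\beta_k$. If $1\in H$, a constant map is balanced, so we assume that $1\notin H$. Let $V_1=0,V_2,\dots$ enumerate a countable $\mathbb Q$-vector space of smooth functions which is dense in $\mathcal C^0(\Sigma)$. We claim that for each $m\ge1$ there is a map $\Phi_m$, with finitely many coordinates, all in $H$, such that
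\begin{equation}\label{eq:almost}
E(\Phi_m)-\int V_j\left(|\Phi_m|^2-1\right)<\Lambda+\frac1m\qquad\text{for }1\le j\le m .
\end{equation}
As the map varies, the vectors of left-hand sides form a convex subset of $\R^m$, since two maps can be combined into $(\sqrt t\,\Phi,\sqrt{1-t}\,\Phi')$. If this set misses the open orthant defined by \eqref{eq:almost}, separation gives a convex combination $V$ of $V_1,\dots,V_m$ such that
$$Q_V(u)+\int V\ge\Lambda+\frac1m\qquad\text{for all }u\in H .$$
Scaling $u$ shows that $Q_V\ge0$ on $H$, so $\ind(V)\le k$. Taking $u=0$ shows that $\int V>\Lambda$. This contradicts Step 1.

\medskip
\noindent\textbf{Step 3: passage to the limit.}
\medskip

By \eqref{eq:almost} with $j=1$ and since $1\notin H$, the sequence $(\Phi_m)$ is bounded in $H^1$. We expand $\Phi_m=\sum_{i\ge0}c_i^m e_i$ in an orthonormal basis $(e_i)$ of eigenfunctions of $\Delta$. After an isometry of the target, given by the Gram--Schmidt process, each vector $c_i^m$ lies in $\R^{i+1}\subset\ell^2$. Along a subsequence, every $c_i^m$ converges. Since $\sum_i(1+\lambda_i)|c_i^m|^2$ is bounded, $\Phi_m$ converges to a map $\Phi$ strongly in $L^2(\Sigma,\ell^2)$ and weakly in $H^1$. The coordinates of $\Phi$ lie in $H$, and
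$$E(\Phi)\le\Lambda+\int V_j\left(|\Phi|^2-1\right)\qquad\text{for all }j .$$
Since the $V_j$ form a dense $\mathbb Q$-vector space, $|\Phi|=1$ almost everywhere, and then $E(\Phi)\le\Lambda$.
\end{proof}

Together with \eqref{eq:hersch}, the proposition gives the formula
$$\Lambda_k(\Sigma,[g])=\sup_{\beta\in L^2(\Sigma)^k}\ \inf\{E(\Phi)\ ;\ \Phi\text{ is $\beta$-balanced}\}.$$

\section{Balanced meromorphic functions}\label{sec2}

We identify $\C\cup\{\infty\}$ with $\Sp^2\subset\R^3$ by stereographic projection. This section is devoted to the following result.

\begin{prop}\label{prop:mero}
Let $\Sigma$ be a closed Riemann surface of genus $\gamma$, let $k\ge1$ and $\beta\in L^2(\Sigma)^k$. There is a $\beta$-balanced holomorphic map $f:\Sigma\to\Sp^2$ of degree at most $\lfloor(\gamma+3k)/2\rfloor$.
\end{prop}

A holomorphic map of degree $d$ has energy $8\pi d$. Hence Proposition \ref{prop:mero} and \eqref{eq:hersch} prove Theorem \ref{theo:yy} for $k\ge1$. For $k=0$, it is enough to note that $Q_V(1)\ge0$.

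Let $X_d$ be the set of holomorphic maps $\Sigma\to\Sp^2$ of degree at most $d$, constants included, with the distance of $L^2(\Sigma,\R^3)$. For $e\ge1$, let $R_e=X_e\setminus X_{e-1}$ be the set of maps of degree exactly $e$. We will show that $X_d$ has no reduced cohomology up to degree $2d-\gamma$. Cohomology means \v Cech cohomology with coefficients in $\Z_2$, and $H^*_c$ denotes cohomology with compact supports. The description of meromorphic functions by pairs of divisors is the one used by Segal \cite{segal}. Vanishing theorems of Lefschetz type were applied to special divisors by Fulton and Lazarsfeld \cite{fl}.

\subsection{Compactness up to bubbles}

Fix $p\in\Sigma$ and let $R_e^*=\{f\in R_e\ ;\ f(p)=1\}$. Let $U_e$ be the set of pairs $(Z,D)$ of effective divisors of degree $e$ on $\Sigma\setminus\{p\}$ with disjoint supports. It is an open subset of the square of the $e$-th symmetric product of $\Sigma\setminus\{p\}$. We denote by $\alpha:U_e\to\operatorname{Jac}(\Sigma)$ the holomorphic map sending $(Z,D)$ to the Abel--Jacobi image of $Z-D$.

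\begin{cl}\label{cl:compact}
The space $X_d$ is compact. On $R_e$, convergence in $L^2$ implies uniform convergence. The map sending a function to its divisors of zeros and poles is a homeomorphism from $R_e^*$ onto $\alpha^{-1}(0)$.
\end{cl}

\begin{proof}
Let $G(x,y)$ be the Green function of $\Sigma$, normalized so that $G(x,y)-\log d(x,y)$ is bounded. We write $G(\cdot,Z)$ for its sum over a divisor $Z$. A sequence $f_n\in R_e$ with zeros $Z_n$ and poles $D_n$ satisfies
\begin{equation}\label{eq:green}
\log|f_n|=c_n+G(\cdot,Z_n)-G(\cdot,D_n)
\end{equation}
for some constants $c_n$. Along a subsequence, $Z_n\to Z$, $D_n\to D$ and $c_n\to c\in[-\infty,+\infty]$. Let $S$ be the union of the supports of $Z$ and $D$.

If $c=\pm\infty$, then $f_n$ converges to the constant $\infty$ or $0$ outside $S$. Otherwise, by Montel's theorem, a subsequence converges locally uniformly outside $S$ to a holomorphic function $f$ with $\log|f|=c+G(\cdot,Z)-G(\cdot,D)$. Thus $f$ is meromorphic with divisor $Z-D$. Its degree is at most $e$, with equality if and only if $Z$ and $D$ are disjoint. In that case $f_n$ is uniformly bounded near $Z$ and $1/f_n$ is uniformly bounded near $D$, so the convergence is uniform on $\Sigma$ by the maximum principle.

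In all cases the subsequence converges in $L^2$. This proves the first two assertions, and the continuity of the divisors on $R_e$. The map $R_e^*\to\alpha^{-1}(0)$ is bijective by Abel's theorem. If $f_n\in R_e^*$ and $(Z_n,D_n)\to(Z,D)\in U_e$, then $c_n$ converges, as we see by evaluating \eqref{eq:green} at $p$. Every limit of $(f_n)$ is then the unique element of $R_e^*$ with divisor $Z-D$. Hence the inverse is continuous.
\end{proof}

\begin{cl}\label{cl:contract}
For every $d$, the inclusion $X_d\subset X_{d'}$ is homotopic to a constant for some $d'>d$.
\end{cl}

\begin{proof}
Let $h$ be a meromorphic function of degree larger than $d$, and let $d'=d+\deg h$. For $f\in X_d$ we set $T(f,t)=f+th$ if $0\le t<\infty$, and $T(f,\infty)=\infty$, with the convention $\infty+th=\infty$. Then $T$ takes values in $X_{d'}$, and it remains to check its continuity.

Let $f_n\to f$ and $t_n\to t$, with $t_n$ finite. Along a subsequence, $f_n\to f$ almost everywhere. If $t<\infty$, then $T(f_n,t_n)\to T(f,t)$ almost everywhere. If $t=\infty$, then by Claim \ref{cl:compact} a subsequence of $f_n/t_n$ converges almost everywhere to some $f'\in X_d$. As $\deg h>d$, the function $f'+h$ is not identically zero, so it is non-zero almost everywhere. Therefore $T(f_n,t_n)=t_n(f_n/t_n+h)\to\infty$ almost everywhere. We conclude by dominated convergence.
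\end{proof}

\subsection{Vanishing of cohomology}

The spaces $R_e$ may be singular and of larger dimension than expected. The next claim, a standard form of the Lefschetz theorem, is insensitive to this.

\begin{cl}\label{cl:stein}
Let $W$ be a Stein manifold of pure complex dimension $n$, and let $Y$ be the common zero set of $r$ holomorphic functions on $W$. Then $H^j_c(Y)=0$ for $j<n-r$.
\end{cl}

\begin{proof}
We argue by induction on $r$. By the theorem of Andreotti and Frankel \cite{af}, the homology of $W$ vanishes in degrees larger than $n$. Poincar\'e duality gives the case $r=0$.

Let the functions be $v_1,\dots,v_r$, and let $Y'$ be the zero set of $v_1,\dots,v_{r-1}$. Then $Y'\setminus Y$ is the zero set of $r-1$ functions in the Stein manifold $W\cap\{v_r\ne0\}$. In the exact sequence
$$H^j_c(Y')\longrightarrow H^j_c(Y)\longrightarrow H_c^{j+1}(Y'\setminus Y),$$
both outer terms vanish for $j<n-r$ by the induction hypothesis.
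\end{proof}

\begin{cl}\label{cl:strata}
For $e\ge1$ and $j<2e-\gamma$, we have $H^j(X_e,X_{e-1})=0$.
\end{cl}

\begin{proof}
The curve $\Sigma\setminus\{p\}$ is affine, so its symmetric products are smooth affine varieties. The pairs of divisors with a common point form a hypersurface, and the complement of a hypersurface in a Stein manifold is Stein. Thus $U_e$ is a Stein manifold of dimension $2e$.

Let $\pi:\C^\gamma\to\operatorname{Jac}(\Sigma)$ be the universal covering, and set
$$W=\{(Z,D,v)\in U_e\times\C^\gamma\ ;\ \alpha(Z,D)=\pi(v)\}.$$
This is a closed complex submanifold of $U_e\times\C^\gamma$ of dimension $2e$, hence a Stein manifold. By Claim \ref{cl:compact}, $R_e^*$ is homeomorphic to the subset $\{v=0\}$ of $W$, which is defined by $\gamma$ holomorphic equations. Claim \ref{cl:stein} gives $H^j_c(R_e^*)=0$ for $j<2e-\gamma$.

Evaluation at $p$ is continuous on $R_e$, so $R_e^*$ is closed in $R_e$. Choose rotations $\rho_w$ depending continuously on $w\in\Sp^2\setminus\{1\}$, with $\rho_w(1)=w$. The map $(w,f)\mapsto\rho_w\circ f$ identifies $\R^2\times R_e^*$ with $R_e\setminus R_e^*$. We obtain the exact sequence
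$$H_c^{j-2}(R_e^*)\longrightarrow H^j_c(R_e)\longrightarrow H^j_c(R_e^*),$$
so that $H^j_c(R_e)=0$ for $j<2e-\gamma$. Finally, $H^j(X_e,X_{e-1})=H^j_c(R_e)$ because $X_e$ and $X_{e-1}$ are compact.
\end{proof}

\begin{cl}\label{cl:acyclic}
The reduced cohomology $\widetilde H^j(X_d)$ vanishes for $j\le2d-\gamma$.
\end{cl}

\begin{proof}
For $e\ge d+1$ we have $j+1<2e-\gamma$. By Claim \ref{cl:strata}, the restriction $\widetilde H^j(X_e)\to\widetilde H^j(X_{e-1})$ is onto. Hence $\widetilde H^j(X_{d'})\to\widetilde H^j(X_d)$ is onto for every $d'>d$. For the integer $d'$ of Claim \ref{cl:contract}, this map is zero.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mero}}

Let $d=\lfloor(\gamma+3k)/2\rfloor$, so that $2d-\gamma\ge3k-1$. The group $\mathcal G\simeq\Z_2\times\Z_2$ of diagonal matrices in $SO(3)$ acts on $X_d$ by composition. The map
$$F:X_d\to(\R^3)^k,\qquad F(f)=\left(\int_\Sigma f\beta_i\,dA\right)_{1\le i\le k},$$
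is continuous and equivariant, and we have to prove that it has a zero. We use the classical cohomological index argument, see \cite{fh}.

Fix $n>3k$ and let $\mathcal G$ act freely on $\Sp^n\times\Sp^n$ by the two antipodal maps. The quotient is $B=\R P^n\times\R P^n$, and $H^*(B)=\Z_2[x,y]/(x^{n+1},y^{n+1})$. The representation $\R^3$ is the sum of the three non-trivial characters of $\mathcal G$. Therefore the vector bundle $\xi\to B$ associated with $(\R^3)^k$ has top Stiefel--Whitney class
$$w_{3k}(\xi)=\left(xy(x+y)\right)^k\ne0 .$$

Consider the bundle $q:(X_d\times\Sp^n\times\Sp^n)/\mathcal G\to B$, with fibre $X_d$. By Claim \ref{cl:acyclic}, the row $0$ of its Leray spectral sequence is $H^*(B)$, and the rows $1,\dots,3k-1$ vanish. No non-zero differential reaches $H^{3k}(B)$, so $q^*$ is injective in degree $3k$ and $w_{3k}(q^*\xi)\ne0$. Thus every section of $q^*\xi$ vanishes somewhere. Since $F$ defines such a section, the proof is complete. \qed

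\section{Localization on hyperbolic surfaces}\label{sec3}

We now prove Theorem \ref{theo:loc}. We use Hassannezhad's estimate \cite[Theorem 1.1]{hassannezhad}. In dimension two, it bounds $\Lambda_k(\Sigma,[g])$ by a universal multiple of $k$ plus a universal multiple of the infimal area of conformal metrics of curvature at least $-1$. By uniformization and the Gauss--Bonnet formula, there is thus a universal constant $C_0$ such that
\begin{equation}\label{eq:hass}
\Lambda_k(\Sigma,[g])\le C_0\left(k+\chi^-(\Sigma)\right)
\end{equation}
for all closed surfaces and all $k\ge1$. We apply it only to an auxiliary surface whose topology is controlled by the index, so that the size of $C_0$ does not affect the coefficient of $\chi^-(\Sigma)$ in Theorem \ref{theo:loc}.

Let $k=\ind(V)$. If $k=0$, then $\int V\le0$. If $k\ge1$ and $\chi(\Sigma)\ge0$, the theorem follows from \eqref{eq:hersch}, Proposition \ref{prop:dual} and \eqref{eq:hass}. By conformal invariance, we assume from now on that $k\ge1$ and that $\Sigma=\Gamma\backslash\Hy^2$ is hyperbolic, with area $2\pi\chi^-(\Sigma)$. The group $\Gamma$ may reverse the orientation. Lifts of points are marked with a tilde, and $C$ denotes constants that depend only on $a$.

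\subsection{A partition of unity}

The number $\frac14$ is the bottom of the spectrum of $\Hy^2$. It plays the same role in the study of the operators $\Delta+aK$ on complete surfaces of curvature $K$, see \cite{castillon}. Since $a>\frac14$, there are $r>0$ and a smooth radial function $\psi$ on $\Hy^2$, compactly supported in the open ball of radius $r$, such that
$$\int_{\Hy^2}\psi^2=1,\qquad\int_{\Hy^2}|\nabla\psi|^2\le a .$$
The following claim is an instance of the IMS localization formula.

\begin{cl}\label{cl:ims}
There are at most $k$ points $y_i\in\Sigma$ and a Lipschitz function $0\le\eta\le1$, vanishing outside $\bigcup_iB(y_i,3r)$, such that
$$Q_V(\eta)\le2\pi a\,\chi^-(\Sigma)-\int_\Sigma V\,dA .$$
\end{cl}

\begin{proof}
We view $\psi$ as a function of the distance and set
$$\eta_y(x)=\Big(\sum_{\tau\in\Gamma}\psi\big(d(\tilde x,\tau\tilde y)\big)^2\Big)^{1/2}.$$
This function is Lipschitz and vanishes unless $d(x,y)<r$. By the Cauchy--Schwarz inequality, $|\nabla\eta_y(x)|^2\le\sum_\tau\psi'(d(\tilde x,\tau\tilde y))^2$. Unfolding the integrals to $\Hy^2$, we find
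$$\int_\Sigma\eta_y(x)^2\,dy=1,\qquad\int_\Sigma|\nabla\eta_y(x)|^2\,dy\le a$$
for almost every $x$. Hence
\begin{equation}\label{eq:average}
\int_\Sigma Q_V(\eta_y)\,dy\le2\pi a\,\chi^-(\Sigma)-\int_\Sigma V\,dA .
\end{equation}

Let $\mathcal B=\{y\in\Sigma\ ;\ Q_V(\eta_y)<0\}$. Points of $\mathcal B$ at mutual distances at least $2r$ give negative directions with disjoint supports. A maximal family $(y_i)$ of such points therefore has at most $k$ elements, and $\mathcal B\subset\bigcup_iB(y_i,2r)$. We set
$$\eta(x)=\left(\int_{\mathcal B}\eta_y(x)^2\,dy\right)^{1/2}.$$
This function takes values in $[0,1]$ and vanishes outside $\bigcup_iB(y_i,3r)$. Again by the Cauchy--Schwarz inequality, $|\nabla\eta|^2\le\int_{\mathcal B}|\nabla\eta_y|^2dy\le a$. Therefore
$$Q_V(\eta)\le\int_{\mathcal B}Q_V(\eta_y)\,dy\le\int_\Sigma Q_V(\eta_y)\,dy,$$
and the claim follows from \eqref{eq:average}.
\end{proof}

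If the family $(y_i)$ is empty, then $\eta=0$ and Theorem \ref{theo:loc} is proved. We assume that it is not empty.

\subsection{The topology of the unstable region}

\begin{cl}\label{cl:topology}
There is a smooth compact domain $\Omega\subset\Sigma$, possibly disconnected, whose interior contains the closed balls $\overline B(y_i,3r)$, and which embeds isometrically into a closed connected Riemannian surface $\widehat\Sigma$ with $\chi^-(\widehat\Sigma)\le Ck$.
\end{cl}

\begin{proof}
Let $\theta\ge0$ be a smooth compactly supported radial function on $\Hy^2$, equal to $1$ on the ball of radius $3r$. We set
$$u(x)=\sum_i\sum_{\tau\in\Gamma}\theta\big(d(\tilde x,\tau\tilde y_i)\big).$$
Then $u$ is smooth, $u\ge1$ on each $\overline B(y_i,3r)$, and unfolding gives $\int_\Sigma(u+|\nabla^2u|)\le Ck$.

The geodesic curvature $\kappa$ of a regular level set of $u$ satisfies $|\kappa|\le|\nabla^2u|/|\nabla u|$. By Sard's theorem and the coarea formula, there is a regular value $t\in(\frac12,1)$ with $\int_{\{u=t\}}|\kappa|\le Ck$. We also have $\Area(\{u\ge t\})\le2\int u\le Ck$.

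Let $\Omega$ be the union of the components of $\{u\ge t\}$ that contain one of the points $y_i$. It has at most $k$ components. By the Gauss--Bonnet formula,
$$-2\pi\chi(\Omega)=\Area(\Omega)-\int_{\partial\Omega}\kappa\le Ck .$$
If $\Omega=\Sigma$, we take $\widehat\Sigma=\Sigma$. Otherwise every component of $\Omega$ has a boundary. We attach a disk to each boundary circle and form the connected sum of the components inside these disks. The resulting surface satisfies $\chi(\widehat\Sigma)\ge\chi(\Omega)-2k$, and we extend the metric of $\Omega$ smoothly to it.
\end{proof}

\subsection{Proof of Theorem \ref{theo:loc}}

Let $\varphi_1,\dots,\varphi_k$ be the first $k$ eigenfunctions of $\Delta-V$ on $\Sigma$. We define $\beta_i\in L^2(\widehat\Sigma)$ to be $\eta\varphi_i$ on $\Omega$ and $0$ elsewhere. By Proposition \ref{prop:dual}, \eqref{eq:hass} and Claim \ref{cl:topology}, there is a $\beta$-balanced map $\Psi$ on $\widehat\Sigma$ with
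$$E(\Psi)\le C_0\left(k+\chi^-(\widehat\Sigma)\right)\le Ck .$$
The map $\eta\Psi$, extended by $0$ outside $\Omega$, belongs to $H^1(\Sigma,\ell^2)$. Its coordinates are orthogonal to $\varphi_1,\dots,\varphi_k$. Since $|\Psi|=1$ and $\eta\le1$,
$$0\le Q_V(\eta\Psi)=Q_V(\eta)+\int_\Omega\eta^2|\nabla\Psi|^2dA\le Q_V(\eta)+Ck .$$
Together with Claim \ref{cl:ims}, this gives $\int_\Sigma V\,dA\le2\pi a\,\chi^-(\Sigma)+Ck$. \qed

\section{Index estimates for minimal surfaces}\label{sec4}

Let $\Sigma$ be a two-sided minimal surface in a three-manifold, with Gauss curvature $K$, and let $V=|A|^2+\Ric(\nu,\nu)$. The Gauss equation reads $2K=R-2\Ric(\nu,\nu)-|A|^2$. It gives two expressions for the potential:
\begin{equation}\label{eq:gauss}
V=R-\Ric(\nu,\nu)-2K=\frac12\left(R+|A|^2\right)-K .
\end{equation}
Here $R-\Ric(\nu,\nu)$ is the trace of $\Ric$ on the tangent plane of $\Sigma$.

\subsection{Proof of Theorem \ref{theo:main}}

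Assume first that $\Sigma$ is orientable of genus $\gamma$, so that $\int K=4\pi(1-\gamma)$. Theorem \ref{theo:yy} and the first expression in \eqref{eq:gauss} give
$$8\pi(\gamma-1)+\int_\Sigma\left(R-\Ric(\nu,\nu)\right)dA\le8\pi\left\lfloor\frac{\gamma+3k}2\right\rfloor .$$
If $\Ric\ge0$, then $\gamma-1\le(\gamma+3k)/2$, that is, $\gamma\le3k+2$. If $\Ric>0$, the integer $\gamma-1$ is strictly smaller than $\lfloor(\gamma+3k)/2\rfloor$. Then $\gamma\le(\gamma+3k)/2$, that is, $\gamma\le3k$. This proves (i).

The second expression in \eqref{eq:gauss} gives
$$4\pi(\gamma-1)+\frac12\int_\Sigma\left(R+|A|^2\right)dA\le4\pi(\gamma+3k).$$
The genus cancels and we obtain (ii).

For (iii), we may assume that $\chi(\Sigma)<0$. Since $R\ge0$, the second expression in \eqref{eq:gauss} shows that $\int V\ge2\pi\chi^-(\Sigma)$. Theorem \ref{theo:loc} with $a=\frac12$ then yields $\pi\chi^-(\Sigma)\le C_{1/2}\,k$. \qed

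\begin{rem}
If $\Sigma$ has mean curvature $H=\operatorname{tr}A$, the two expressions in \eqref{eq:gauss} acquire the non-negative terms $H^2$ and $\frac12H^2$. Theorem \ref{theo:main} therefore also holds for closed two-sided surfaces of constant mean curvature, with $k$ the number of negative eigenvalues of the Jacobi operator. This number exceeds the volume-preserving index by at most one.
\end{rem}

\subsection{Free boundary minimal surfaces}

Linear index bounds for free boundary minimal surfaces are known in convex Euclidean domains and under extrinsic pinching conditions \cite{sargent}\cite{acs2}. Proposition \ref{prop:mero} gives such a bound for general ambient metrics.

\begin{cor}
Let $N$ be a three-manifold with $\Ric\ge0$ and weakly convex boundary. Let $\Sigma$ be a compact orientable two-sided free boundary minimal surface immersed in $N$, of genus $\gamma$, with $b$ boundary components and Morse index $k$. Then
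$$\gamma+b\le3k+2 .$$
\end{cor}

\begin{proof}
Let $\mathrm{II}\ge0$ be the second fundamental form of $\partial N$. The index form of $\Sigma$ is
$$Q(u)=\int_\Sigma\left(|\nabla u|^2-Vu^2\right)dA-\int_{\partial\Sigma}\mathrm{II}(\nu,\nu)\,u^2\,dL .$$
It is non-negative on the orthogonal complement in $L^2(\Sigma)$ of its first $k$ eigenfunctions. We embed $\Sigma$ isometrically into a closed surface of genus $\gamma$ and extend these eigenfunctions by $0$. Proposition \ref{prop:mero} provides a balanced map, which we take constant if $k=0$. Testing $Q$ on the restrictions of its coordinates to $\Sigma$, we get
$$\int_\Sigma V\,dA+\int_{\partial\Sigma}\mathrm{II}(\nu,\nu)\,dL\le4\pi(\gamma+3k).$$
Since $\Sigma$ meets $\partial N$ orthogonally, the geodesic curvature of $\partial\Sigma$ is $\mathrm{II}(T,T)\ge0$, where $T$ is the unit tangent vector. By \eqref{eq:gauss} and the Gauss--Bonnet formula, the left-hand side is at least
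$$-2\int_\Sigma K\,dA\ge-4\pi\chi(\Sigma)=4\pi(2\gamma+b-2).$$
The corollary follows.
\end{proof}

\end{document}
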